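\documentclass[leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[subsection]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Th]{Remark}
\newtheorem{Question}{Question}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\cq}{\mathcal{Q}}
\newcommand{\cu}{\mathcal{U}}
\newcommand{\vep}{\varepsilon}
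\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\re}{Re}

\title{On the fluctuations of visible lattice points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R(x)=\sum_{n\le x}\varphi(n)-3x^2/\pi^2$ be the error in the count of visible lattice points. We show that $R(x)>Tx$ holds with frequency $\exp(-\exp((1+o(1))T^2/C^2))$, where $C=0.1847\ldots$ is explicit. This disproves a prediction of Lemke Oliver and Soundararajan. It also shows that, outside a very thin set, Montgomery's lower bound $x\sqrt{\log\log x}$ is the true size of $R(x)$, rather than his conjectured $x\log\log x$. The proof determines the maximal discrepancy of the sieve over the whole underlying odometer. It rests on a decomposition of the sums $\sum g(n)e(x/n)/n$ into major and minor parts which holds for every real $x$, however large. Finally, we find the second term in the entropy of wide strips of the subshift of visible points, and we prove that these strips are not intrinsically ergodic.
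\end{abstract}

\tableofcontents

\section*{Introduction}
Let
$$
V:=\Z^2\setminus\bigcup_{p\text{ prime}}p\Z^2
$$
be the set of {\em visible lattice points}, the basic planar example of a $\mathscr{B}$-free set. Call a subset of $\Z^2$ {\em admissible} if, for each prime $p$, it misses a coset of $p\Z^2$. The orbit closure $\XX$ of $V$ consists of all admissible sets. It is hereditary and has entropy $(6/\pi^2)\log2$, see \cite{PH}, \cite{BH}. Ku\l aga-Przymus, Lema\'nczyk and Weiss \cite{KLW} described the invariant measures of one-dimensional $\mathscr{B}$-free systems and proved intrinsic ergodicity (see \cite{Ce} for number fields). Their method is to record the missing residue classes as a point of an odometer, on which the only invariant measure is Haar measure. It therefore concerns typical choices of residue classes. In this paper we determine how far the sieve can be pushed by the most atypical choices.

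This is the question behind a classical problem. The triangle $0<b\le a\le x$ contains
$$
\sum_{n\le x}\varphi(n)=\frac3{\pi^2}x^2+R(x)
$$
points of $V$. Walfisz \cite{Wa} showed that $R(x)\ll x(\log x)^{2/3}(\log\log x)^{4/3}$. Montgomery \cite{Mo} proved $R(x)=\Omega_\pm(x\sqrt{\log\log x})$, and he conjectured that
\beq\label{mont}
R(x)\ll x\log\log x\quad\text{and}\quad R(x)=\Omega_\pm(x\log\log x).
\eeq
Lemke Oliver and Soundararajan \cite[Theorem 1.3]{LS} proved that $R(x)/x$ has a limiting distribution, and that $R(x)>Tx$ with frequency at most $\exp(-Ae^{cT}/T)$, where $c=\pi^2/(3e^\gamma)$. They noted that Montgomery's construction gives only the lower bound $\exp(-\exp(T^{2+\vep}))$. In agreement with~\eqref{mont}, they predicted a lower bound of the same shape as their upper bound.

This prediction turns out to be false. Let
$$
K:=\frac1{\sqrt2}\prod_{p\equiv3\,(4)}(1-p^{-2})^{-1/2}=0.76422\ldots,\qquad
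C:=\frac{3e^{\gamma/2}}{16K\sqrt\pi}=0.1847\ldots,
$$
so that $K$ is the Landau--Ramanujan constant. In Section~\ref{s3}, we will prove the following.

\begin{Th}\label{thA}
For each $0<\vep<1$ there is $T_0$ such that, whenever $T_0\le T\le(1-\vep)C\sqrt{\log\log X}$, we have for either sign
$$
\exp\big(-e^{(1+\vep)T^2/C^2}\big)\le\frac1X\meas\{x\in[X,2X]:\pm R(x)>Tx\}\le\exp\big(-e^{(1-\vep)T^2/C^2}\big).
$$
\end{Th}

In particular, $\limsup\pm R(x)/(x\sqrt{\log\log x})\ge C$. On the other hand, $|R(x)|\le Cx\sqrt{\log\log x}$ on $[X,2X]$ outside a set of measure $X\exp(-(\log X)^{1-o(1)})$.

The source of Theorem~\ref{thA} is a result without any exceptional set. Let $\psi(t):=t-\lfloor t\rfloor-1/2$, let $P(z):=\prod_{p\le z}p$, and put
$$
F_z(x):=\sum_{n\mid P(z)}\frac{\mu(n)}n\,\psi\Big(\frac xn\Big).
$$
Sieve $\Z^2$ by the primes up to $z$, and sum the densities of the columns $x<a\le x+N$. The deviation of this sum from its mean is exactly $F_z(x)-F_z(x+N)$. As $x$ varies, all choices of residue classes occur. The trivial bound is $F_z(x)\ll\log z$, and it is attained if $\mu$ is replaced by $|\mu|$. Our main result, proved in Section~\ref{s2}, is:

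\begin{Th}\label{thB}
For either sign, $\displaystyle\sup_{x\in\R}\pm F_z(x)=(C+o(1))\sqrt{\log z}$ as $z\to\infty$.
\end{Th}

The lower bound refines Montgomery's construction: $x$ is a quarter of an odd integer divisible by all primes $p\equiv3\bmod4$ up to $z$. The work lies in showing that no other choice of residue classes does better.

We do not settle the pointwise conjecture~\eqref{mont}. However, we have
\beq\label{Rx}
\frac{R(x)}x=-\sum_{n\le D}\frac{\mu(n)}n\psi\Big(\frac xn\Big)+O(1)\qquad(1\le x\le D\le2x),
\eeq
and we can control a long initial part of this sum for every $x$.

\begin{Cor}\label{corC}
For each fixed $B\ge3$, as $x\to\infty$,
$$
\Big|\sum_{n\le\exp((\log\log x)^B)}\frac{\mu(n)}n\psi\Big(\frac xn\Big)\Big|\le(C+o(1))\sqrt{\log\log x}.
$$
\end{Cor}

Thus the second half of~\eqref{mont} can hold only if $\mu(n)$ correlates with $\psi(x/n)$ for $n$ far beyond every power of $\log x$.

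In Section~\ref{s4}, we return to dynamics. Let $\XX_N$ be the set of admissible subsets of $\{1,\ldots,N\}\times\Z$, with the vertical shift $S$.

\begin{Th}\label{thD}
As $N\to\infty$,
$$
\frac{h_{top}(S,\XX_N)}{\log2}=\frac6{\pi^2}N+\Big(\frac3{8\pi K}+o(1)\Big)\sqrt{\log N}.
$$
Moreover, $(S,\XX_N)$ has more than one measure of maximal entropy for all large $N$.
\end{Th}

The strips are therefore arithmetic instances of the hereditary systems without intrinsic ergodicity that were found in \cite{KLW}.

All these results depend on Theorem~\ref{minor} in Section~\ref{s1}. It says that a sum $\sum g(n)e(x/n)/n$ is large only if $x$ lies near a rational number whose numerator has many prime factors, and it locates the integers $n$ responsible. There is no restriction on the size of $x$, so the methods of van der Corput and Vinogradov do not apply. The model is the theory of $\sum g(n)e(n\alpha)/n$ due to Montgomery and Vaughan \cite{MV} and to Granville and Soundararajan \cite{GS}, see also \cite{GL}. The principle that at most one character matters comes from \cite{GS}. We also turn congruences modulo many small primes into an algebraic relation, as in \cite{HV}, and glue local data into a global object, in the spirit of \cite{MRT}, \cite{Wal}.

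\section{Sums over reciprocals}\label{s1}
\subsection{Basic properties}\label{basic}
We write $e(t):=e^{2\pi it}$. A bar over an integer denotes its inverse modulo the denominator of the fraction in which it stands. The denominator of $\xi\in\Q$ in lowest terms is $\den\xi$. Throughout Sections~\ref{s1} and~\ref{s2}, $z$ is large and
$$
\La:=\log z,\quad \la:=\log\La,\quad W:=\La^{60},\quad w:=\La^{300},\quad Z:=\exp(2\La^2).
$$
All estimates are uniform in $x\in\R$. Let $\cn$ be the set of divisors of $P(z)$. The {\em weight} of a set of positive integers is $\wt(\mathcal A):=\sum_{n\in\mathcal A}1/n$. By Mertens' theorems, $\wt(\cn)\ll\La$, the divisors of $P(w)$ have weight $O(\la)$, and the primes in $(w,z]$ have weight at most $\la-1$. For $y\ge2$, Rankin's trick and the upper bound sieve give
\begin{gather}
\wt\{n\mid P(y):n>y^u\}\ll e^{-u}\log y,\label{rankin}\\
|\{1<n\le t:(n,P(y))=1\}|\ll t/\log y.\label{sieve}
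\end{gather}

For $\xi\in\Q$, let $\cp_\xi$ be the set of primes in $(w,z]$ which divide the numerator of $\xi$. We call $\xi$ a {\em centre} of $x$ if
$$
\den\xi\le Z,\qquad|x-\xi|\le Z,\qquad\wt(\cp_\xi)\ge\La^{-15}.
$$
A prime is {\em shared} if it lies in $\cp_\xi$ for two different centres of $x$.

\begin{Lemma}\label{centres}
We have:
\begin{enumerate}[(i)]
\item If $\xi\ne\xi'$ have denominators at most $Z$ and $|\xi-\xi'|\le3Z$, then $|\cp_\xi\cap\cp_{\xi'}|\le\La^2$.
\item Each $x$ has at most $\La^{16}$ centres. The shared primes have weight at most $\La^{34}/w$, and $\sum_\xi\wt(\cp_\xi)\le\la$, the sum being over the centres.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) The common primes divide $(\xi-\xi')\den\xi\den\xi'$, a non-zero integer of size at most $3Z^3$.

(ii) For any $t\le2\La^{16}$ centres, inclusion-exclusion and (i) give
$$
t\La^{-15}\le\sum\wt(\cp_\xi)\le\la-1+t^2\La^2/w\le\la.
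$$
Hence $t\le\la\La^{15}$, and all three claims follow.
\end{proof}

For a centre $\xi$ of $x$, set
$$
\cm_\xi:=\{n\in\cn:\den(\xi/n)\le W,\ |x-\xi|\le Wn\},\qquad\cm:=\bigcup_\xi\cm_\xi.
$$
Since $w>W$, every prime factor $p>w$ of an element of $\cm_\xi$ belongs to $\cp_\xi$.

\begin{Th}\label{minor}
Let $\vep>0$, $x\in\R$, and let $g$ be multiplicative with $|g|\le1$. For all integers $1\le|h|\le\La$ and all intervals $I\subset(0,\infty)$,
\begin{gather}
\sum_{n\in\cn\setminus\cm}\frac{g(n)}ne\Big(\frac{hx}n\Big)\ll_\vep\La^\vep,\label{min1}\\
\sum_{n\in I\cap(\cn\setminus\cm)}\frac{g(n)}n\psi\Big(\frac xn\Big)\ll_\vep\La^\vep.\label{min2}
\end{gather}
\end{Th}

\subsection{Tools}
By Vaaler \cite{Va}, for each integer $H\ge1$ there are $c_h\ll1/|h|$ such that, for all $t\in\R$,
\beq\label{vaaler}
\Big|\psi(t)-\sum_{1\le|h|\le H}c_he(ht)\Big|\le\frac1{2H+2}\sum_{|h|\le H}\Big(1-\frac{|h|}{H+1}\Big)e(ht).
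\eeq

\begin{Lemma}\label{cutoff}
For each interval $I\subset(0,\infty)$ there is a complex measure $\nu$ on $[-\La^2,\La^2]$, of total variation $O(\la)$, such that
$$
\sum_{n\in\cn}\frac1n\Big|\mathbf 1_I(n)-\int n^{-it}\,d\nu(t)\Big|\ll1.
$$
\end{Lemma}
\begin{proof}
By~\eqref{rankin}, we may assume that $I\subset[1,\exp(\La^2)]$. Let $\omega$ be the trapezoidal function which equals $1$ on $\log I$ and vanishes at distance at least $1$ from it. Replacing $\mathbf 1_I(n)$ by $\omega(\log n)$ costs $O(1)$. We have $\widehat\omega(t)\ll\min(\La^2,|t|^{-1},t^{-2})$. Apply Fourier inversion and drop the range $|t|>\La^2$.
\end{proof}

\begin{Lemma}\label{bilinear}
Let $(a,b)=1$, $T\in\R$, $R,R'\ge1$ and $\Theta:=b(1+|T|/(RR'))$. Let $\alpha_r,\beta_{r'}$ be bounded by $1$ and supported on integers coprime to $b$ in $(R,2R]$ and $(R',2R']$, respectively. Then
$$
\sum_{r,r'}\alpha_r\beta_{r'}\,e\Big(\frac{a\,\overline{rr'}}b+\frac T{rr'}\Big)\ll RR'\Big(\frac1\Theta+\frac1R+\frac1{R'}+\frac\Theta{RR'}\Big)^{1/2}.
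$$
\end{Lemma}
\begin{proof}
We use the double large sieve \cite[Lemma 2.4]{BI}. For two finite families of points of $\R^2$ with $|x_j|\le X_j$, $|y_j|\le Y_j$, and coefficients bounded by $1$, it states that
$$
\Big|\sum_{\mathbf x,\mathbf y}\alpha_{\mathbf x}\beta_{\mathbf y}e(\mathbf x\cdot\mathbf y)\Big|^2\ll(1+X_1Y_1)(1+X_2Y_2)B_1B_2.
$$
Here $B_1$ counts the pairs with $|x_j-x_j'|\le1/(2Y_j)$ for $j=1,2$, and $B_2$ counts those with $|y_j-y_j'|\le1/(2X_j)$. Take $\mathbf x=(\bar r,R/r)$, where $0\le\bar r<b$, and $\mathbf y=(\{a\overline{r'}/b\},T/(Rr'))$. We may use $(X_1,X_2)=(b,1)$ and $(Y_1,Y_2)=(1,\Theta/b)$. Two integers counted by $B_1$ are congruent modulo $b$ and differ by $O(Rb/\Theta)$. Hence $B_1\ll R(1+R/\Theta)$, and similarly $B_2\ll R'(1+R'/\Theta)$.
\end{proof}

The next lemma produces a set which is equidistributed modulo $p$ from far fewer than $\log p$ random generators.

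\begin{Lemma}\label{sample}
Let $p$ be a prime, $k,D\ge2$, and let $H\ge(\log D)^2$ be an integer. Let $t_1,\ldots,t_k$ be independent random elements of $\F_p^\times$, each taking any given value with probability at most $D/(p-1)$. Take independent copies $t_{i,j}$ of $t_i$, $1\le j\le H$. With probability at least $1-k(k+1)/D$,
$$
\max_{a\in\F_p^\times}\Big|\frac1{H^k}\sum_{j_1,\ldots,j_k}e\Big(\frac{at_{1,j_1}\cdots t_{k,j_k}}p\Big)\Big|\ll_k\frac D{\sqrt p}+\Big(\frac{\log D}{\sqrt H}\Big)^{k-1}\sqrt{\log p}.
$$
\end{Lemma}
\begin{proof}
For a function $f$ on $\F_p^\times$, put
$$
M_if(a):=\E f(at_i),\qquad\Delta_if(a):=\frac1H\sum_jf(at_{i,j})-M_if(a).
$$
These operators commute, and their norms on $\ell^\infty$ are at most $2$. We have to bound $\prod_i(M_i+\Delta_i)f_0$, where $f_0(a)=e(a/p)$. Expand the product. The inequality $|\sum\alpha_s\beta_te(ast/p)|\le\sqrt p\,\|\alpha\|_2\|\beta\|_2$ shows that the terms with at least two factors $M_i$ are $O_k(D/\sqrt p)$.

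For the other $k+1$ terms we use the subgaussian norm
$$
\|Y\|_*:=\inf\{s>0:\E\exp(|Y|^2/s^2)\le2\}.
$$
We regard functions on $\F_p^\times$ as random variables for the uniform measure. The average of $H$ independent copies of $Y-\E Y$ has norm $O(\|Y\|_*/\sqrt H)$, see \cite[Section 2.6]{Ve}. Moreover, by Jensen's inequality,
\beq\label{jensen}
\E\exp(|Y|^2/s^2)\le2D\ \Longrightarrow\ \|Y\|_*\le s\sqrt{\log_2(2D)}.
\eeq
Fix $f$. By~\eqref{jensen}, for each $a$ the variable $f(at_i)$ has norm $O(\|f\|_*\sqrt{\log D})$. Hence $\E\exp(|\Delta_if(a)|^2/s^2)\le2$ for all $a$, with some $s\ll\|f\|_*\sqrt{(\log D)/H}$. Average over $a$, and apply Markov's inequality and then~\eqref{jensen}. With probability at least $1-1/D$, we obtain
$$
\|\Delta_if\|_*\ll\frac{\log D}{\sqrt H}\|f\|_*.
$$
Each of the $k+1$ terms arises from a function bounded by $1$ by applying at least $k-1$ independent operators $\Delta_i$. It remains to iterate the last estimate and to note that $\max|f|\le\|f\|_*\sqrt{\log(2p)}$.
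\end{proof}

\subsection{Proof of Theorem~\ref{minor}}
\subsubsection{Outline of the proof}
Almost every $n\in\cn$ has several small prime factors $p,m_1,\ldots,m_k$ and a much larger prime factor $q$. Freeze the other factors, so that the phase becomes $y/(pm_1\cdots m_kq)$. If there is no cancellation, we proceed in three steps.
\begin{itemize}
\item The residues of $\lfloor y/q\rfloor$ modulo a small sample of the $m_i$ almost determine its residue modulo $p$. Hence the latter residue is the same for many $q$.
\item The points $(q,\lfloor y\rfloor\bmod q)$ are then collinear modulo so many primes $p$ that they are collinear in $\Z^2$. The line yields a centre.
\item Once a centre is known, the phase has a small denominator. Lemma~\ref{bilinear}, applied to two further prime factors, removes all $n\notin\cm$.
\end{itemize}

Fix $0<\vep<1$ and put $k:=\lceil12/\vep\rceil+1$, $\delta:=1/\La$. Partition $(w,z]$ into intervals $(P,\rho P]$, with a common ratio $1+\La^{-3}\le\rho\le1+2\La^{-3}$. A {\em cell} is the set of primes in such an interval. By the prime number theorem in short intervals \cite{Hu}, the cell in $(P,\rho P]$ has at least $P/(2\La^4)$ elements.

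\subsubsection{One large prime}
\begin{Prop}\label{line}
Let $I_0<I_1<\ldots<I_k<J$ be distinct cells. Let $M$ be the right endpoint of the interval defining $I_k$, and $U$ the left endpoint of that defining $J$. Assume that
\beq\label{gap}
\log U\ge\La^\vep\log M.
\eeq
Choose $p\in I_0$, $m_i\in I_i$, $q\in J$ uniformly and independently, and put $m:=m_1\cdots m_k$. Suppose that $y\in\R$ and
$$
\Big|\E\,\alpha(pm)\beta(q)\,e\Big(\frac y{pmq}\Big)\Big|\ge\delta
$$
for some functions $\alpha,\beta$ bounded by $1$. Then there are integers $A$ and $1\le\kappa\le U^{0.01}$ such that $|y-A/\kappa|\le U^{1.01}$ and $\wt\{p\in I_0:p\mid A\}\ge\La^{-14}$.
\end{Prop}
\begin{proof}
Write $\lfloor y\rfloor=qn_q+\ell_q$ with $0\le\ell_q<q$. Since $|y/q-n_q|<1$ and $p>w$,
$$
\E_{p,q}\Big|\E_m\,\alpha(pm)e\Big(\frac{n_q}{pm}\Big)\Big|\ge\frac\delta2.
$$

{\em Step 1: sampling.} Draw $H:=\lceil\La^{\vep/2}\rceil$ independent copies of each $m_i$. Let $\E'_m$ be the average over the resulting $H^k$ products, and set
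$$
G_p(n):=\E'_m\,\alpha(pm)e\Big(\frac n{pm}\Big).
$$
By the triangle inequality, $\E_{p,q}|G_p(n_q)|$ has expectation at least $\delta/2$. Call $p$ {\em good} if $|\E'_me(a\overline m/p)|\le\delta^2/128$ for all $a\in\F_p^\times$. The variable $m_i$ falls into any given class modulo $p$ with probability at most $4\La^4/p$. So Lemma~\ref{sample} applies to the inverses of the $m_i$, with $D=\La^5$. As $(k-1)\vep/4\ge3$, its bound is $o(\delta^2)$. Thus each $p$ is good with probability $1-O(\La^{-5})$. We can therefore fix a sample such that
\beq\label{edge}
p\text{ is good and }|G_p(n_q)|\ge\delta/8
\eeq
for a proportion at least $\delta/8$ of the pairs $(p,q)$. Let $Q$ be the product of the sampled primes. By~\eqref{gap}, $Q\le M^{kH}=U^{o(1)}$, and also $\La=U^{o(1)}$.

{\em Step 2: common residues.} For a proportion at least $\delta/16$ of the $q\in J$, condition~\eqref{edge} holds for a proportion at least $\delta/16$ of the $p\in I_0$. Among these $q$, choose a set $\cq_1$ of size $U^{1-o(1)}$ on which $n_q$ has a fixed residue $b$ modulo $Q$. Since $1/(pm)\equiv\overline m/p+\overline p/m\bmod1$, for $q\in\cq_1$ we have $G_p(n_q)=\Gamma_p(n_q\bmod p)$, where
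$$
\Gamma_p(a):=\E'_m\,\alpha(pm)\,e\Big(\frac{b\overline p}m\Big)e\Big(\frac{a\overline m}p\Big).
$$
For good $p$, let $S_p:=\{a\in\F_p:|\Gamma_p(a)|\ge\delta/8\}$. We use the Hal\'asz--Montgomery argument. With suitable $|\zeta_a|=1$,
$$
\frac\delta8|S_p|\le\E'_m\Big|\sum_{a\in S_p}\zeta_ae\Big(\frac{a\overline m}p\Big)\Big|\le\Big(|S_p|+\frac{\delta^2}{128}|S_p|^2\Big)^{1/2}.
$$
Hence $|S_p|\le128/\delta^2$. Pick $a_p\in S_p$ at random, or arbitrarily in $\F_p$ if $p$ is not good or $S_p=\emptyset$. Put
$$
I(q):=\{p\in I_0:n_q\equiv a_p\bmod p\},\qquad\theta:=\delta^3/4096.
$$
For $q\in\cq_1$, the expected size of $I(q)$ is at least $2\theta|I_0|$. So we can fix the $a_p$, and a set $\cq\subset\cq_1$ with $|\cq|\ge\theta|\cq_1|$, such that $|I(q)|\ge\theta|I_0|$ for all $q\in\cq$. Note that
\beq\label{modline}
\lfloor y\rfloor\equiv a_pq+\ell_q\bmod p\qquad(p\in I(q)).
\eeq

{\em Step 3: a line.} By H\"older's inequality, the mean of $|I(q_1)\cap I(q_2)\cap I(q_3)|$ over $\cq^3$ is at least $\theta^3|I_0|$. Hence a proportion at least $\theta^3/2$ of the triples satisfy
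\beq\label{rich}
|I(q_1)\cap I(q_2)\cap I(q_3)|\ge\theta^3|I_0|/2.
\eeq
By~\eqref{modline}, every prime in this intersection divides the determinant with rows $(1,q_i,\ell_{q_i})$. The determinant is $O(z^2)$, while $\theta^3|I_0|\gg\La^{287}$. It therefore vanishes.

Choose $q_1\ne q_2$ for which~\eqref{rich} holds with at least $\theta^3|\cq|/4$ values of $q_3$. The line through $(q_1,\ell_{q_1})$ and $(q_2,\ell_{q_2})$ then contains $U^{1-o(1)}$ integer points of $[0,2U]^2$. Write its equation as $\kappa\ell+jq=c$, where $\kappa\ge1$ and $(\kappa,j)=1$. Consecutive integer points on it differ by $(\kappa,-j)$. So $\kappa,|j|\le U^{o(1)}$ and $|c|\le U^{1+o(1)}$.

Put $A:=\kappa\lfloor y\rfloor-c$. Then $|y-A/\kappa|\le U^{1.01}$. For $p\in I(q_1)\cap I(q_2)$, congruence~\eqref{modline} gives
$$
A\equiv q_1(\kappa a_p-j)\equiv q_2(\kappa a_p-j)\bmod p.
$$
Hence $p\mid A$, unless $p$ is one of the at most $\La$ primes in $I_0$ dividing $q_1-q_2$. The primes so obtained have weight $\gg\theta^3\La^{-4}\gg\La^{-13}$.
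\end{proof}

\subsubsection{General case}
We prove~\eqref{min1} with $2\vep$ in place of $\vep$. By Lemma~\ref{centres}, at a cost of $O(1)$ we may assume that $g$ vanishes on the shared primes. Discard the $n$ with two prime factors in one cell. They have weight $O(\La\cdot\La^{-3}\la)$. Discard also those with fewer than $k+4$ prime factors above $w$, which have weight $O(\la^{k+4})$. Write each remaining $n$ as
$$
n=d\,v\,q\,r\,r',
$$
where $v=pm_1\cdots m_k$ is the product of the $k+1$ smallest prime factors above $w$, and $q<r<r'$ are the three largest prime factors.

A {\em box} is the set of such $n$ with given $d$ and given cells for these $k+4$ primes. Within a box, the primes run independently over their cells. By~\eqref{rankin}, the boxes with $d>\exp(\La^2)$ have total weight $O(1)$. If~\eqref{gap} fails for a box, then all prime factors of $dq$ above $w$ lie in $(m_k,m_k^{3\La^\vep}]$. So these boxes have total weight $O(\la^{k+4}\La^\vep)$. Discard both kinds.

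Fix one of the remaining boxes, and let $U,R,R'$ be the left endpoints for $q,r,r'$. The sum of $g(n)e(hx/n)/n$ over the box equals $O(\wt(\text{box}))$ times an average
\beq\label{avg}
\E\,\alpha(v)\beta(q)\beta_1(r)\beta_2(r')\,e(hx/n).
\eeq
The coefficients are bounded by $1$, and $\beta_1$ vanishes on the shared primes. Call a centre $\xi$ {\em relevant} if
$$
\den(\xi/d)\le U^{0.02},\qquad|x-\xi|\le dRR'U^{1.02}.
$$

Fix $r,r'$ and suppose that the average over $v,q$ is at least $\delta$ in modulus. Apply Proposition~\ref{line} to $y=hx/(drr')$, and set $\xi:=Adrr'/(\kappa h)$. Then
$$
\den(\xi/d)\le\kappa|h|,\qquad|x-\xi|\le drr'U^{1.01},\qquad\wt(\cp_\xi)\ge\La^{-14}-\La/w.
$$
So $\xi$ is a relevant centre. Moreover, $r,r'\in\cp_\xi$ because $r,r'>\kappa|h|$. It follows that, up to $O(\delta)$, the average~\eqref{avg} is the sum over relevant $\xi$ of the same averages with the factor $\mathbf 1_{\cp_\xi}(r)\mathbf 1_{\cp_\xi}(r')$ inserted.

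Now fix a relevant $\xi$, as well as $v$ and $q$. Put $n_0:=dvq$ and write $h\xi/n_0=a/b$ in lowest terms. For $r,r'\in\cp_\xi$ we have $rr'\mid a$, whence
$$
e\Big(\frac{hx}n\Big)=e\Big(\frac{a\,\overline{rr'}}b+\frac T{rr'}\Big),\qquad T:=\frac{h(x-\xi)}{n_0}.
$$
Since $v=U^{o(1)}$ and $\xi$ is relevant, the parameter of Lemma~\ref{bilinear} satisfies $\Theta\le U^{1.1}$. Also $\Theta\ge W/\La$, unless
\beq\label{left}
\den(\xi/n_0)\le W\quad\text{and}\quad|x-\xi|\le Wn_0RR'.
\eeq
Recall that $R,R'\ge U$. When~\eqref{left} fails, Lemma~\ref{bilinear} therefore bounds the average over $r,r'$ by $O(\La^8(W/\La)^{-1/2})$. Summed over at most $\La^{16}$ centres, this is $O(\delta)$.

We are left with the $n$ for which $r,r'\in\cp_\xi$ and~\eqref{left} holds for some centre $\xi$. Such a centre is automatically relevant. Since $\den(\xi/n)=\den(\xi/n_0)$, these $n$ lie in $\cm$. Conversely, each element of $\cm_\xi$ in the box is of this kind, unless $|x-\xi|/W\le n<2|x-\xi|/W$. Over all boxes, these exceptions have weight
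$$
\ll\sum_\xi\sum_{r\in\cp_\xi}\frac1r\le\la.
$$
Thus the remaining boxes contribute $O(\delta\La+\la)$ to~\eqref{min1}, which proves that estimate.

Next, take $H=\lfloor\La\rfloor$ in~\eqref{vaaler}. Use~\eqref{min1} for $g$ on the left side and for the constant function $1$ on the right side. This gives~\eqref{min2} for $I=(0,\infty)$. Finally, apply this case to $g(n)n^{-it}$ and use Lemma~\ref{cutoff}. \qed

\section{Extreme values on the odometer}\label{s2}
For $1\le Y\le\infty$, let $F_z(x;Y)$ be the part of the sum $F_z(x)$ with $n\le Y$.

\subsection{Dominant characters}
Let $\chi$ be a character of modulus at most $W^2$, and let $|t|\le2\La^2$. Then, uniformly,
\beq\label{SW}
\sum_{w<p\le z}\frac{\chi(p)}{p^{1+it}}=o(\la)\ \text{ for non-principal }\chi,\qquad\re\sum_{w<p\le z}\frac1{p^{1+it}}\ge-o(\la).
\eeq
Indeed, for fixed $\eta>0$ the primes in $(w,\exp(\La^\eta)]$ have weight at most $\eta\la$. For the larger primes, use the Siegel--Walfisz theorem and partial summation. In the principal case, note that $\int\cos(tv)\,dv/v$ is bounded below, uniformly over subintervals of $(0,\infty)$.

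For $\xi\in\Q$ put $S_\xi(\chi,t):=\sum_{p\in\cp_\xi}\chi(p)p^{-1-it}$. Let $\chi$ be odd and primitive, of conductor at most $W$. We call the pair $(\xi,\chi)$ {\em dominant} if
$$
-\re S_\xi(\chi,t)\ge0.38\la\quad\text{for some }|t|\le\La^2.
$$

\begin{Lemma}\label{unique}
Let $|x-x'|\le z$. There is at most one dominant pair $(\xi,\chi)$ in which $\xi$ is a centre of $x$ or of $x'$. Its character is real.
\end{Lemma}
\begin{proof}
Suppose that $(\xi_1,\chi_1)$ and $(\xi_2,\chi_2)$ are two such pairs, with parameters $t_1,t_2$. Put $u_j(p):=\chi_j(p)p^{-it_j}$ and $a_j:=-\re u_j$. All sums below are over $w<p\le z$.

If $\xi_1=\xi_2$ then $\chi_1\ne\chi_2$. By~\eqref{SW} and the Cauchy--Schwarz inequality,
$$
0.76\la\le\sum\frac{|a_1+a_2|+a_1+a_2}{2p}\le\frac12\Big(\la\sum\frac{|u_1+u_2|^2}p\Big)^{1/2}+o(\la)\le\frac\la{\sqrt2}+o(\la).
$$
This is a contradiction. If $\xi_1\ne\xi_2$, we use
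$$
\max(a_1,a_2,0)\le(3+a_1+a_2-a_1a_2)/4.
$$
This holds at the vertices of $[-1,1]^2$, and hence on the whole square by convexity in each variable. By Lemma~\ref{centres}~(i) and~\eqref{SW},
$$
0.76\la\le\sum\frac{\max(a_1,a_2,0)}p+O(1)\le\frac34\la+o(\la),
$$
again a contradiction. Finally, if $(\xi,\chi)$ is dominant then so is $(\xi,\overline\chi)$.
\end{proof}

We record two elementary identities. First, let $\Pi$ be square-free, $t\ge1$, and $\sigma_\Pi(t):=\sum_{u\mid\Pi,\,u\le t}\mu(u)/u$. Then
$$
t\sigma_\Pi(t)=|\{n\le t:(n,\Pi)=1\}|+\{t\}+\sum_{u\mid\Pi,\ 1<u\le t}\mu(u)\{t/u\}.
$$
The first two terms add up to a number in $[0,t]$. Using~\eqref{sieve}, we obtain
\beq\label{partial}
|\sigma_\Pi(t)|\le2,\qquad\text{and}\qquad\sigma_\Pi(t)\in[0,1]+O(1/\la)\ \text{ if }(\Pi,P(w))=1.
\eeq

Second, let $q>1$ and let $\chi$ be primitive of conductor $f\mid q$. Set
$$
\gamma_q(\chi):=\frac1{\varphi(q)}\sum_{\substack{c\bmod q\\(c,q)=1}}\chi(c)\psi\Big(\frac cq\Big),\qquad B_\chi:=\sum_{c\bmod f}\chi(c)\psi\Big(\frac cf\Big).
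$$
Then $\psi(a/q)=\sum_\chi\gamma_q(\chi)\overline\chi(a)$ for $(a,q)=1$, and $\sum_\chi|\gamma_q(\chi)|^2\le1/4$. For even $\chi$ we have $\gamma_q(\chi)=0$. For odd $\chi$, M\"obius inversion and the relation
\beq\label{distr}
\sum_{j\bmod r}\psi\Big(\frac{t+j}r\Big)=\psi(t)
\eeq
give
\beq\label{gamma}
\gamma_q(\chi)=\frac{B_\chi}{\varphi(q)}\prod_{p\mid q}(1-\chi(p)).
\eeq
If $\chi$ is moreover real, then $|B_\chi|=\sqrt f\,L(1,\chi)/\pi$. For $f>4$ this is the class number $h(-f)$.

For $\xi=A/b$ in lowest terms, let $\cu_\xi$ be the set of divisors of $(A,P(z))$. For real odd primitive $\chi$ of conductor $f$, put
$$
c(\xi,\chi):=\chi(A)\sum_{\substack{s\le W/b\\(s,A)=1,\ f\mid bs}}\frac{\mu(s)}s\gamma_{bs}(\chi).
$$

\begin{Prop}\label{major}
If $\xi$ is a centre of $x$ and $(\xi,\chi)$ is dominant, then
$$
F_z(x;Y)=c(\xi,\chi)\sum_{\substack{u\in\cu_\xi\\W^2|x-\xi|<u\le Y}}\frac{\mu(u)\chi(u)}u+O(\La^{2/5}).
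$$
If there is no such pair, then $F_z(x;Y)\ll\La^{2/5}$.
\end{Prop}
\begin{proof}
By Theorem~\ref{minor}, we may restrict the sum to $\cm$. The elements of $\cm_\xi$ which do not divide $P(w)$ have weight $\ll\la(e^{\wt(\cp_\xi)}-1)$. So, by Lemma~\ref{centres}, the union of the $\cm_\xi$ with $\wt(\cp_\xi)\le\la/3$ has weight $O(\la^2\La^{1/3})$. At most two centres remain, and their sets $\cm_\xi$ overlap in weight $O(\la)$. It suffices to evaluate the sum over one such set.

Let $\xi=A/b$ and $T:=|x-\xi|$. Write $n=su$ with $u\in\cu_\xi$ and $(s,A)=1$. Then $\den(\xi/n)=bs$, so the conditions of summation are $s\le W/b$ and $T/W\le su\le Y$. Replace the second condition by $u\in I:=(W^2T,Y]$. This affects only $u\in[T/W^2,W^2T]\cup[Y/W,Y]$, and costs $O(\la^2)$. Now $|x/n-\xi/n|<W^{-2}$.

Fix $s$ and put $q:=bs$. If $q=1$, then $\psi(x/n)=\pm1/2+O(W^{-2})$ with a constant sign. The sum over $u$ is then $O(1)$ by~\eqref{partial}. If $q>1$, then $\xi/n$ is at distance at least $1/W$ from $\Z$, so
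$$
\psi(x/n)=\sum_\chi\gamma_q(\chi)\overline\chi(A)\chi(u)+O(W^{-2}).
$$
The character for which $(\xi,\chi)$ is dominant, if present, gives the stated main term after summation over $s$.

The remaining characters add up to a function of $u$ which is bounded by $1$. Apply Lemma~\ref{cutoff} to the sum of this function against $\mu(u)\mathbf 1_I(u)/u$, and remove the divisors of $P(w)$. These steps cost $O(\la^2)$. By the Euler product, what is left is
\beq\label{rest}
\ll\la^2\max_{|t|\le\La^2}\ \sideset{}{'}\sum_\chi|\gamma_q(\chi)|\,\Big|\prod_{p\in\cp_\xi}\Big(1-\frac{\chi(p)}{p^{1+it}}\Big)-1\Big|,
\eeq
where the sum is over the odd characters which are not dominant. The product equals $e^{-S_\xi(\chi,t)}(1+O(1/w))$. Hence the last factor is $\ll\La^{0.38}(|S_\xi(\chi,t)|+1/w)$. By orthogonality and the Brun--Titchmarsh inequality, as $w>q^2$,
$$
\sum_\chi|S_\xi(\chi,t)|^2\le\varphi(q)\sum_{c\bmod q}\Big(\sum_{\substack{w<p\le z\\p\equiv c\,(q)}}\frac1p\Big)^2\ll\la^2.
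$$
So~\eqref{rest} is $O(\la^3\La^{0.38})$ by Cauchy--Schwarz. Summation over $s$ adds one more factor $\la$.
\end{proof}

\subsection{Size of the main term}
In this subsection, $\chi$ is real, odd and primitive, of conductor $f\le W$. Put
\begin{gather*}
c_\chi:=\frac{|B_\chi|}{\varphi(f)}\prod_{p\mid f}(1-p^{-2}),\\
V_\chi(Y):=\wt\{v\in\cn:v\le Y,\ \chi(p)=-1\text{ for all }p\mid v\}.
\end{gather*}

\begin{Lemma}\label{size}
Uniformly in $\chi$, in $\xi\in\Q$ and in intervals $I\subset(0,Y]$,
$$
\Big|c(\xi,\chi)\sum_{u\in\cu_\xi\cap I}\frac{\mu(u)\chi(u)}u\Big|\le(1+o(1))c_\chi V_\chi(Y)+O(\la^2).
$$
\end{Lemma}
\begin{proof}
Let $\xi=A/b$. We may assume that $b\le W$ and $(A,f)=1$, since otherwise $c(\xi,\chi)=0$.

Factor $u=vu_1u_2$. Here $v$ consists of the primes with $\chi(p)=-1$, while $u_1$ and $u_2$ consist of the other primes up to $w$ and above $w$, respectively. Replacing the condition $u\in I$ by $vu_2\in I$ costs $\ll\sum_{u_1\mid P(w)}(1+\log u_1)/u_1\ll\la^2$. The sum over $u_1$ then becomes a product of factors $1-1/p$. The sum over $u_2$ vanishes if $v>Y$. Otherwise it has modulus at most $1+O(1/\la)$, by~\eqref{partial}. Hence
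\beq\label{usum}
\Big|\sum_{u\in\cu_\xi\cap I}\frac{\mu(u)\chi(u)}u\Big|\le(1+o(1))\sum_{v\le Y}\frac1v+O(\la^2),
\eeq
where $v$ runs over the divisors of $A$ that are counted by $V_\chi(Y)$.

Next, drop the condition $s\le W/b$ in $c(\xi,\chi)$. By~\eqref{gamma}, the error is $\ll|B_\chi|W^{-0.9}\ll W^{-1/3}$, which is negligible. The completed sum is $\pm B_\chi$ times an Euler product over $p\nmid A$. If $p^j\,\|\,b$, the factor at $p$ is as follows.
\begin{itemize}
\item For $p\nmid f$ and $j=0$, it is $1-\frac{1-\chi(p)}{p(p-1)}\in[0,1]$.
\item For $p\nmid f$ and $j\ge1$, it is $(1-\chi(p))(1-p^{-2})/\varphi(p^j)$. This lies in $[0,1]$, except that it equals $3/2$ when $p^j=2$ and $\chi(2)=-1$.
\item For $p^i\,\|\,f$ with $i\ge1$, it is $(1-p^{-2})/\varphi(p^j)$ if $j\ge i$, it is $-1/(p\varphi(p^i))$ if $j=i-1$, and it vanishes otherwise. Its modulus is at most $(1-p^{-2})/\varphi(p^i)$.
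\end{itemize}
Thus the completed sum has modulus at most $c_\chi$, or at most $3c_\chi/2$ in the exceptional case. In that case $A$ is odd, so the sum over $v$ in~\eqref{usum} is at most $\frac23V_\chi(Y)+O(1)$. Since $c_\chi\le1/2$, the lemma follows.
\end{proof}

Let $\chi_4$ be the non-principal character modulo $4$. We have $B_{\chi_4}=-1/2$ and $c_{\chi_4}=3/16$.

\begin{Lemma}\label{best}
Uniformly in $\chi$,
$$
c_\chi V_\chi(\infty)\le(C+o(1))\sqrt\La,\qquad c_\chi V_\chi(z)\le\Big(\frac3{8\pi K}+o(1)\Big)\sqrt\La.
$$
For $\chi=\chi_4$ both estimates are asymptotic equalities.
\end{Lemma}
\begin{proof}
We have
$$
V_\chi(\infty)^2=\prod_{\substack{p\le z\\\chi(p)=-1}}(1-p^{-2})\prod_{\substack{p\le z\\p\nmid f}}\frac{1-\chi(p)/p}{1-1/p}.
$$
The theorems of Mertens and Siegel--Walfisz give, uniformly,
\begin{gather*}
c_\chi^2V_\chi(\infty)^2\sim\frac{e^\gamma}{\pi^2}G(\chi)\La,\\
G(\chi):=\frac{L(1,\chi)}{\varphi(f)}\prod_{p\mid f}(1-p^{-2})^2\prod_{\chi(p)=-1}(1-p^{-2}).
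\end{gather*}
Now $G(\chi_4)=9\pi/(256K^2)>0.189$, and $e^\gamma G(\chi_4)/\pi^2=C^2$.

We claim that $G(\chi)<0.188$ for every other $\chi$. As $|B_\chi|\le\varphi(f)/2$, we have $G(\chi)\le\pi/(2\sqrt f)$, which settles $f\ge70$. For $4<f<70$, use $L(1,\chi)/\varphi(f)=\pi h(-f)/(\sqrt f\,\varphi(f))$. The fundamental discriminants with $31\le f<70$ have $h(-f)\le5$ and $\varphi(f)\ge16$, so this ratio is below $0.18$. The same holds for $f=11,19,20,23,24$, where $h(-f)=1,1,2,3,2$. For the remaining conductors $f=3,7,8,15$, the value $G(\chi)$ is at most
$$
0.303\cdot\tfrac{64}{81}\cdot\tfrac34,\qquad0.198\cdot\tfrac89,\qquad0.278\cdot\tfrac9{16},\qquad0.203\cdot\tfrac{64}{81},
$$
respectively. Each of these is below $0.18$. This proves the first assertion.

For fixed $\chi$, the primes with $\chi(p)=-1$ have density $1/2$. Wirsing's theorem \cite{Wi} then gives $V_\chi(z)\sim V_\chi(\infty)/(e^{\gamma/2}\Gamma(3/2))$. Moreover, $C/(e^{\gamma/2}\Gamma(3/2))=3/(8\pi K)$. This proves the second assertion for bounded $f$. For large $f$, use $V_\chi(z)\le V_\chi(\infty)$ and $G(\chi)\le\pi/(2\sqrt f)$.
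\end{proof}

\subsection{Proof of Theorem~\ref{thB}}
The upper bound follows from Proposition~\ref{major} and Lemmas~\ref{size} and~\ref{best}, with $Y=\infty$. The lower bound follows from Lemma~\ref{best} and the next lemma, which is a variant of the construction in \cite{Mo}.

\begin{Lemma}\label{construct}
For each $Y$ and either sign there is an odd integer $A$ such that
$$
\pm F_z(A/4;Y)\ge\tfrac3{16}V_{\chi_4}(Y)-O(1),
$$
and such that the primes $p\le z$ dividing $A$ are exactly those with $p\equiv3\bmod4$.
\end{Lemma}
\begin{proof}
Let $A_0$ be the product of these primes, and fix $\epsilon=\pm1$. Take $A=A_0j$, where $j$ is a uniformly random unit modulo $4P(z)$ subject to $\chi_4(A)=\epsilon$. Write $n\in\cn$ as $2^ivs$, where $v\mid A_0$ and $s$ is composed of primes $1\bmod4$. Put $q:=2^{i+2}s$. Then $A/v$ is uniform among the units $c$ modulo $q$ with $\chi_4(c)=\epsilon\chi_4(v)$. Hence
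$$
\E\,\psi\Big(\frac A{4n}\Big)=\epsilon\chi_4(v)\gamma_q(\chi_4).
$$
By~\eqref{gamma}, $\gamma_q(\chi_4)$ vanishes if $s>1$ and equals $-2^{-i-2}$ if $s=1$. Since $\mu(v)\chi_4(v)=1$,
$$
\E\,F_z(A/4;Y)=-\epsilon\Big(\frac14V_{\chi_4}(Y)-\frac1{16}V_{\chi_4}(Y/2)\Big)=-\frac{3\epsilon}{16}V_{\chi_4}(Y)+O(1).
$$
Choose $\epsilon$ according to the sign, and then choose $j$.
\end{proof}

\section{The error term $R(x)$}\label{s3}
Formula~\eqref{Rx} follows from
$$
\sum_{n\le x}\varphi(n)=\frac12\sum_{n\le D}\mu(n)\Big\lfloor\frac xn\Big\rfloor\Big(\Big\lfloor\frac xn\Big\rfloor+1\Big)=\frac12\sum_{n\le D}\mu(n)\Big(\Big(\frac xn-\psi\Big(\frac xn\Big)\Big)^2-\frac14\Big).
$$
In this section, $\PP$ refers to a real $x$ chosen uniformly modulo a square-free common period of the functions considered. By $\PP_X$ we denote normalized Lebesgue measure on $[X,2X]$.

\subsection{Removing large primes}
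Let $f(x)=\sum_{n\le M}a_n\psi(x/n)/n$, where the $a_n$ are real and supported on square-free integers. Write $n=sr$ with $s=(n,P(z))$. By~\eqref{distr}, the conditional expectation of $f$ given $x\bmod P(z)$ is
$$
f^{(z)}(x)=\sum_{n\le M}\frac{a_n}{sr^2}\psi\Big(\frac xs\Big).
$$

\begin{Lemma}\label{conc}
Assume that $\sum_{d\mid n}|a_n|/n\le B/d$ for every $d\ge1$, the sum being over $n$. Let $z\ge2$ and $\eta>0$, and let $l\ge1$ be an integer. Then
\begin{gather}
\PP\big(|f-f^{(z)}|>\eta\ \big|\ x\bmod P(z)\big)\le2\exp(-\eta^2z/B^2),\label{conc1}\\
\PP_X\big(|f-f^{(z)}|>\eta\big)\ll\Big(\frac{lB^2}{z\eta^2}\Big)^l+\frac1X\Big(\frac{BM}\eta\Big)^{2l}.\label{conc2}
\end{gather}
\end{Lemma}
\begin{proof}
Given $x\bmod P(z)$, the residues of $\lfloor x\rfloor$ modulo the primes $p>z$ are independent. Changing the residue modulo $p$ changes $f$ by at most $c_p:=B/p$. McDiarmid's inequality \cite{Mc} bounds the probability in~\eqref{conc1} by $2\exp(-2\eta^2/\sum_{p>z}c_p^2)$, as required.

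Consequently, $\E(f-f^{(z)})^{2l}\le2(lB^2/z)^l$. On expanding the power, each term has period at most $M^{2l}$. So the same moment for $\PP_X$ differs by $O((BM)^{2l}/X)$. Markov's inequality gives~\eqref{conc2}.
\end{proof}

\begin{Lemma}\label{chain}
For large $z$ and any $z_1\ge z$,
$$
\PP\big(|F_{z_1}-F_z|>3\ \big|\ x\bmod P(z)\big)\le\exp\big(-z/(\log z)^3\big).
$$
\end{Lemma}
\begin{proof}
Put $y_i:=\min(z^{2^i},z_1)$ for $i\ge0$. Whenever $y_i<z_1$, apply~\eqref{conc1} to $f=F_{y_{i+1}}$, with $y_i$ in place of $z$, with $B\ll\log y_i$ and with $\eta=2^{-i}$. Here
$$
f^{(y_i)}=F_{y_i}\prod_{y_i<p\le y_{i+1}}(1-p^{-2})=F_{y_i}+O\Big(\frac{\log y_i}{y_i}\Big).
$$
The exceptional probabilities add up to $O(\exp(-cz/(\log z)^2))$ for some $c>0$.
\end{proof}

\begin{Prop}\label{model}
Let $\ell:=\log\log X$ and $z_1:=\frac12\log X$. For large $X$, we have
$$
R(x)/x=-F_{z_1}(x)+O(1)
$$
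outside a set of $\PP_X$-measure at most $\exp(-(\log X)/\ell^{11})$.
\end{Prop}
\begin{proof}
Use~\eqref{Rx} with $D=2X$, and split the sum into four ranges. We cut the two middle ranges into $O(\log X)$ blocks, each contained in an interval $(M,2M]$. In each case, $f$ denotes the sum over the range or block.

{\em The range $n\le\exp(\ell^4)$.} By~\eqref{rankin}, $f^{(z_1)}=F_{z_1}+O(1)$. Apply~\eqref{conc2} with $z=z_1$, $B=2\ell^4$, $\eta=1$ and $l=\lfloor(\log X)/\ell^{10}\rfloor$. The exceptional probability is $\ll(8/\ell^2)^l+X^{-1/2}$.

{\em The range $\exp(\ell^4)<n\le X^{1/8}$.} Take $z=M^{1/\ell^2}\ge\exp(\ell^2)$. By~\eqref{rankin},
$$
f^{(z)}\ll(e^{-\ell^2}+1/z)\log z\ll1/\log X.
$$
Apply~\eqref{conc2} with $B=2$, $\eta=1/\log X$ and $l=\lfloor\log X/(8\log M)\rfloor$. The exceptional probability is $\ll z^{-l/2}+X^{-1/2}\ll\exp(-(\log X)/(32\ell^2))$.

{\em The range $X^{1/8}<n\le X^{0.9}$.} For an integer $h\ne0$, the frequencies $h/n$ are $\gg M^{-2}$ apart. So, for $|a_n|\le1$, the large sieve inequality shows that $\sum_{M<n\le2M}a_ne(hx/n)/n$ has mean square $\ll(1+M^2/X)/M\ll X^{-1/10}$ on $[X,2X]$. By~\eqref{vaaler} with $H=\lfloor X^{1/100}\rfloor$, the mean square of $f$ is $O(X^{-1/50})$. Thus $|f|\le1/\log X$ outside a set of probability $O(X^{-1/60})$.

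{\em The range $X^{0.9}<n\le2X$.} Here we show that $f=O(1)$ for every $x$. Split the range into $O(X^{0.1})$ intervals according to the value of $j=\lfloor x/n\rfloor+1$. The $j$th interval has length $O(X/j^2)$. On it, $\psi(x/n)/n$ has supremum and variation $O(j/X)$. By Ramachandra \cite{Ra},
$$
\sum_{y<n\le y+H}\mu(n)\ll H/\log y+y^{0.6}\qquad(0\le H\le y).
$$
Partial summation now gives $f\ll\sum_j\big((j\log X)^{-1}+jX^{-0.4}\big)\ll1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thA}}
The function $F_{z_1}$ has period $X^{1/2+o(1)}$. Hence the probabilities, under $\PP$ and under $\PP_X$, of any event defined by $F_{z_1}$ agree within a factor of $2$. Put
$$
z_-:=\exp\big((1-\vep/2)T^2/C^2\big),\qquad z_+:=\exp\big((1+\vep/2)T^2/C^2\big).
$$
By the assumption on $T$, we have $z_+\le(\log X)^{1-\vep}$. So the exceptional probability in Proposition~\ref{model} is at most $e^{-3z_+}$.

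By Theorem~\ref{thB}, $|F_{z_-}|\le(1-\vep/10)T$ everywhere once $T$ is large. Lemma~\ref{chain} and Proposition~\ref{model} therefore give
$$
\PP_X(|R(x)|>Tx)\le2\exp\big(-z_-/(\log z_-)^3\big)+e^{-3z_+}.
$$
This implies the upper bound.

The function $F_{z_+}$ is linear with bounded slope on each interval $[j,j+1)$, $j\in\Z$. By Theorem~\ref{thB}, we have $\mp F_{z_+}\ge(1+\vep/10)T$ on one such interval. Condition on this interval modulo $P(z_+)$ in Lemma~\ref{chain}. Since $P(z_+)=e^{(1+o(1))z_+}$, we obtain
$$
\PP_X(\pm R(x)>Tx)\ge\frac1{4P(z_+)}-e^{-3z_+}\ge e^{-2z_+}.
$$
This implies the lower bound. \qed

\subsection{Proof of Corollary~\ref{corC}}
Let $\ell:=\log\log x$. Use the notation of Section~\ref{basic} with $z:=\exp(\ell^B)$, and put $y:=\La^{20}\log x$. Then $w<y<z$ and $x>Z$. So every centre of $x$ has a non-zero numerator of size at most $x^2$. The primes above $y$ which divide this numerator have weight $O(\La^{-20})$. Hence the elements of $\cm$ which do not divide $P(y)$ have weight $\ll\La\cdot\La^{16}\cdot\La^{-20}$.

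Apply~\eqref{min2} with $I=(0,z]$ and $\vep=1/(4B)$, first to $\mu$ and then to the restriction of $\mu$ to the divisors of $P(y)$. Together with~\eqref{rankin}, this gives
$$
\sum_{n\le z}\frac{\mu(n)}n\psi\Big(\frac xn\Big)=F_y(x;z)+O(\ell^{1/4})=F_y(x)+O(\ell^{1/4}).
$$
Since $\log y\sim\ell$, Theorem~\ref{thB} completes the proof. \qed

\begin{Question}
Is $\limsup_{x\to\infty}\pm R(x)/(x\sqrt{\log\log x})=C$? By Theorem~\ref{thA} and Corollary~\ref{corC}, it would suffice to show, for a single $B\ge3$, that the terms of~\eqref{Rx} with $n>\exp((\log\log x)^B)$ add up to $o(\sqrt{\log\log x})$.
\end{Question}

\section{Strips in the subshift of visible points}\label{s4}
In this section we prove Theorem~\ref{thD}. We use the notation of Section~\ref{basic} with $z:=N$.

\subsection{Entropy}
Primes above $N$ impose no condition on a subset of the strip. By the Chinese Remainder Theorem, $\XX_N$ is thus the union, over integers $x$ modulo $P(N)$, of the hereditary systems generated by the periodic points
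$$
\eta_x:=\{(a,b)\in\{1,\ldots,N\}\times\Z:(x+a,b,P(N))=1\}.
$$
The mean number of points of $\eta_x$ in a row is
$$
D(x):=\sum_{a=1}^N\ \prod_{p\le N,\ p\mid x+a}\Big(1-\frac1p\Big)=\sum_{a=1}^N\ \sum_{n\in\cn,\ n\mid x+a}\frac{\mu(n)}n.
$$
Counting subsets of $\eta_x$, as in \cite[Section 3]{KLW}, we find
$$
h_{top}(S,\XX_N)=\log2\cdot\max_xD(x).
$$

\begin{Lemma}\label{rows}
Uniformly in $x\in\Z$,
$$
D(x)=\frac6{\pi^2}N+F_N(x;N)-F_N(x+N;N)+O(\la).
$$
\end{Lemma}
\begin{proof}
The interval $(x,x+N]$ contains $N/n+\psi(x/n)-\psi((x+N)/n)$ multiples of $n$. So the terms with $n\le N$ give the stated expression, up to $O(1)$.

Given $n>N$, multiply its prime factors in decreasing order until the product $m$ first exceeds $N$. Then $m/p\le N<m$, where $p$ is the least prime factor of $m$. For fixed $m$ and $a$ with $m\mid x+a$, the corresponding terms $\mu(n)/n$ add up to
$$
\frac{\mu(m)}m\prod_{p'<p,\ p'\mid x+a}\Big(1-\frac1{p'}\Big).
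$$
Each $m$ divides $x+a$ for at most one $a$. By~\eqref{sieve}, the terms with $n>N$ therefore contribute at most
$$
\sum_m\frac1m\le\sum_{p\le N}\frac1p\sum_{\substack{N/p<u\le N\\(u,P(p))=1}}\frac1u\ll\la
$$
in modulus.
\end{proof}

Apply Proposition~\ref{major} at $x$ and at $x+N$. By Lemma~\ref{unique}, at most one dominant pair is involved. Hence $D(x)-6N/\pi^2$ is either $O(\La^{2/5})$, or has the form
\beq\label{Dx}
\pm c(\xi,\chi)\sum_{u\in\cu_\xi\cap I}\frac{\mu(u)\chi(u)}u+O(\La^{2/5})
\eeq
for an interval $I\subset(0,N]$. Lemmas~\ref{size} and~\ref{best} give the upper bound for the entropy.

For the lower bound, take $A$ from Lemma~\ref{construct}, with $Y=N$ and the positive sign. Put $x:=\lfloor A/4\rfloor$. Then $F_N(x;N)=F_N(A/4;N)+O(1)$. Moreover, $A/4$ is a centre of $x+N$ and $(A/4,\chi_4)$ is dominant. At $x+N$ the sum in Proposition~\ref{major} is empty, so $F_N(x+N;N)\ll\La^{2/5}$. The entropy formula now follows from Lemmas~\ref{rows} and~\ref{best}.

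\subsection{More than one measure of maximal entropy}
Let $x$ maximize $D$. Take a random vertical translate of $\eta_x$, and erase its points independently with probability $1/2$. The resulting invariant measure $\nu_x$ has entropy $D(x)\log2$, which is maximal. For a prime $p\le N$, the $a$th column of a $\nu_x$-typical configuration misses a residue class modulo $p$ if and only if $p\mid x+a$.

Suppose that $\nu_x$ is the only measure of maximal entropy. Then it is invariant under the reflection $a\mapsto N+1-a$. It follows that every prime $p\le N$ divides $2x+N+1$. So $\xi:=x+(N+1)/2$ is an integer divisible by all odd primes up to $N$. By Lemma~\ref{centres}~(i), neither $x$ nor $x+N$ has any other centre. In the definition of $c(\xi,\chi)$ we have $b=1$, and only $s\le2$ can contribute. Since $f\ge3$, this gives $c(\xi,\chi)=0$ for every $\chi$. By~\eqref{Dx},
$$
D(x)=6N/\pi^2+O(\La^{2/5}).
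$$
For large $N$, this contradicts the entropy formula. \qed

\end{document}
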